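\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Maximum Modulus Algebras on Surfaces]{Maximum Modulus Algebras on Surfaces and a Topological Characterization of Analytic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a point-separating algebra of continuous functions on a topological surface, if it obeys the local maximum modulus principle, consists of holomorphic functions for a unique complex structure. This solves a problem originating in work of Rudin from the 1950s. It follows that a uniform algebra whose maximal ideal space is a disk, and whose Shilov boundary is the boundary circle, is a subalgebra of the disk algebra after a change of variable. It also follows that a pseudoconcave topological surface in $\C^2$ is a complex curve. The proof combines the duality for modules over the disk algebra used by Anderson, Cima, Levenberg and Ransford with the nonplanarity of the graph $K_{3,3}$.
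\end{abstract}

\maketitle

\section{Introduction} \label{intro}

\noindent Let $X$ be a locally compact Hausdorff space. If $N \subset X$ is compact, we write $\partial N$ for its boundary in $X$ and $\|f\|_N$ for the maximum of $|f|$ on $N$, with the convention $\|f\|_{\emptyset}=0$. When $X$ is an open Riemann surface, every holomorphic function $f$ satisfies
\begin{equation} \|f\|_N = \|f\|_{\partial N} \quad \mbox{for all compact } N \subset X. \label{eq:max} \end{equation}
We shall prove a converse in which only the topology of $X$ is given, and the complex structure has to be recovered from (\ref{eq:max}). By a \emph{local maximum modulus algebra} on $X$ we mean a complex algebra of continuous functions which contains the constants, separates points, and whose members all satisfy (\ref{eq:max}). It need not be closed or finitely generated.

The subject begins with Rudin \cite{R1}. Let $\D$ be the open unit disk, $\T$ the unit circle and $A(\D)$ the disk algebra. Rudin proved in 1953 that if an algebra $A \subset C(\overline{\D})$ contains $1$ and $z$, and if $\|f\|_{\overline{\D}} = \|f\|_{\T}$ for all $f \in A$, then $A \subset A(\D)$. If $z \notin A$, the most one can expect is that $A$ becomes a subalgebra of $A(\D)$ after a homeomorphism of $\overline{\D}$. In 1958 Rudin \cite{R2} showed that this can fail even when $A$ separates points. His example concerns the maximum principle on the disk as a whole, and it leaves the following problem.

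\begin{problem} \label{problem} Let $A \subset C(\overline{\D})$ be an algebra which contains the constants and separates points. Suppose that (\ref{eq:max}) holds on $\D$ for all $f \in A$. Is there a homeomorphism $\psi$ of $\overline{\D}$ such that $f \circ \psi \in A(\D)$ for all $f \in A$? Is this true at least when $A$ is a uniform algebra with maximal ideal space $\overline{\D}$ and Shilov boundary $\T$?
\end{problem}

The second question is a special case of the first, because of Rossi's theorem \cite{Ro}: a uniform algebra satisfies (\ref{eq:max}) on the complement of its Shilov boundary in its maximal ideal space.

The classical results on analytic structure assume that some member of $A$ has small fibers. If one function in $A$ has totally disconnected fibers in $\D$, then Sto\"{\i}low's theorem provides a complex structure, and Rudin's theorem applies. The theorems of Bishop \cite{Bi}, Basener \cite{Ba}, and Aupetit and Wermer \cite{AuW} require a function which is proper over a plane domain and has sufficiently many finite or countable fibers. In Problem \ref{problem} no such function is given, and it is conceivable at the outset that every fiber of every function is a union of continua reaching $\T$. Nor can one dispense with the topology of the disk: Stolzenberg \cite{St1} and Wermer \cite{W2} constructed sets in $\C^2$ on which the polynomials satisfy (\ref{eq:max}) and which contain no analytic disk. We know of no earlier answer to either question in Problem \ref{problem}.

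We show that both answers are affirmative. In fact one need not even assume that $X$ is a surface. Call $X$ \emph{locally planar} if each point has a neighborhood homeomorphic to a subset of $\R^2$. Riemann surfaces are allowed to be disconnected.

\begin{theorem} \label{main} Let $A$ be a local maximum modulus algebra on a locally planar space $X$. Then $X$ is a topological surface without boundary, and it has a unique complex structure for which all the functions in $A$ are holomorphic.
\end{theorem}

\begin{corollary} \label{disk} Under the hypotheses of Problem \ref{problem}, there is a homeomorphism $\psi$ of $\overline{\D}$ such that $f \circ \psi \in A(\D)$ for all $f \in A$.
\end{corollary}

\begin{corollary} \label{uniform} Let $A$ be a uniform algebra with maximal ideal space $M$ and Shilov boundary $\Gamma$. If $M$ is a subset of a surface, then $M \setminus \Gamma$ is open in that surface, and is a Riemann surface on which the functions in $A$ are holomorphic. In particular, if $M$ has empty interior in the surface, then $\Gamma = M$.
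\end{corollary}

There is a parallel question for a relatively closed subset $X$ of an open set in $\C^n$. The polynomials are known to satisfy (\ref{eq:max}) on $X$ in each of the following cases:
\begin{enumerate}
\item[i.] $X = \hat{K}_P \setminus K$, where $\hat{K}_P$ is the polynomial hull of a compact set $K$ (\cite{Ro});
\item[ii.] $X$ is the part in $\C^n \setminus K$ of the closure of the projective hull of a compact set $K$ (\cite{HL}, section 12);
\item[iii.] $n=2$ and $X$ is \emph{pseudoconcave}, that is, each point of $X$ is the center of a ball $B$ with $B \setminus X$ pseudoconvex (\cite{W1}, \cite{Sl1}).
\end{enumerate}
Hartogs \cite{Ha} proved that a pseudoconcave graph of a continuous function is a complex curve. Analyticity is also known when $X$ has locally finite two-dimensional Hausdorff measure (see \cite{HL} and the references there). The next theorem requires neither a projection nor a bound on area, and shows that for these sets being an analytic curve is a topological property.

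\begin{theorem} \label{curves} Let $X$ be a nonempty relatively closed subset of an open set $\Omega \subset \C^n$, and suppose that the polynomials satisfy (\ref{eq:max}) on $X$. Then the following are equivalent:
\begin{enumerate}
\item $X$ is a complex analytic subvariety of $\Omega$ of pure dimension one;
\item each point of $X$ has a neighborhood in $X$ homeomorphic to a subset of a finite two-dimensional simplicial complex.
\end{enumerate}
In particular, a pseudoconcave topological surface in $\C^2$ is a complex curve.
\end{theorem}

Our starting point is the work of Anderson, Cima, Levenberg and Ransford \cite{ACLR}. They regard a maximum principle as a bounded point evaluation on a module over the disk algebra, represent it by a measure using the Hahn--Banach theorem, and obtain from this measure a Hardy space function for each generator of the module. One consequence, which extends results of Rudin and Wermer, is the following (\cite{ACLR}, Corollary 2.3).

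\begin{theorem} \label{aclr} Let $\phi \in C(\overline{\D})$. Suppose that for each $z \in \D$ there is a constant $C_z$ with $|a(z)+b(z)\phi(z)| \leq C_z \|a+b\phi\|_{\T}$ for all $a,b \in A(\D)$. Then $\phi$ is holomorphic in $\D$.
\end{theorem}

In section \ref{modules} we carry out their duality argument with an arbitrary $f \in A$ in the role of the coordinate function. Multiplying the resulting Hardy space functions gives a maximum principle for configurations of points in a common fiber of $f$. In section \ref{fibers}, which contains the main new argument, we use it to move a large configuration in three different directions. In a planar space this produces a forbidden drawing of $K_{3,3}$, and so limits the size of the fibers. The results stated above are deduced in section \ref{structure}.

Several other ideas are borrowed. The maximum principle on fiber products goes back, for proper maps, to Senichkin \cite{Se}; a proof by products of $H^\infty$ functions, and its application to discriminants, can be found in Chapter 11 of \cite{AW}. General product theorems of this kind are due to S{\l}odkowski \cite{Sl2}, and we claim no novelty for the statement of Proposition \ref{product}. The passage from finite fibers to analytic structure follows Bishop \cite{Bi}. The counting in section \ref{fibers} was suggested by Moore's theorem \cite{Mo} that a family of disjoint triods in the plane is countable.

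\section{Modules and fiber products} \label{modules}

\noindent In this section $X$ is a locally compact metrizable space. We begin with two standard facts. The first localizes a failure of the maximum principle.

\begin{lemma} \label{localize} Let $A$ be an algebra of continuous functions on $X$ which contains the constants and separates points, and let $Y \subset X$ be closed. If $A|_Y$ is not a local maximum modulus algebra on $Y$, then there is a point $y_0 \in Y$ such that for every sufficiently small compact neighborhood $N$ of $y_0$ in $X$, some $g \in A$ satisfies
\[ \|g\|_{Y \cap N} > \|g\|_{Y \cap \partial N}. \]
\end{lemma}

\begin{proof} Let $L \subset Y$ be a compact set for which (\ref{eq:max}) fails in $Y$. Then the Shilov boundary of $A|_L$ contains a point $y_0$ interior to $L$ relative to $Y$. Let $N$ be so small that $Y \cap N \subset L$. The closed set $L \setminus \operatorname{int} N$ does not contain the Shilov boundary, so $\|g\|_L > \|g\|_{L \setminus \operatorname{int} N}$ for some $g \in A$. This $g$ has the required property.
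\end{proof}

For the rest of the section, $A$ is a local maximum modulus algebra on $X$. Note that the restriction of $A$ to an open subset of $X$ is again such an algebra.

\begin{lemma} \label{continuum} Let $L \subset X$ be compact, let $G$ be a uniform limit on $L$ of functions in $A$, and let $p \in L$ with $G(p) \neq 0$. Then the component of $p$ in $E = \{x \in L : |G(x)| \geq |G(p)|\}$ meets $\partial L$.
\end{lemma}

\begin{proof} If it does not, then, since $E$ is compact, $p$ lies in a relatively open and closed subset $E_0$ of $E$ disjoint from $\partial L$. Choose a compact neighborhood $N \subset L$ of $E_0$ with $N \cap E = E_0$. Then $\|G\|_{\partial N} < |G(p)|$. The same inequality holds for a sufficiently good approximant in $A$, contrary to (\ref{eq:max}).
\end{proof}

The next lemma is modeled on Theorem 2.1 of \cite{ACLR}. We do not assume that $f$ is proper, and so part of $\partial N$ has to be included over every point of the circle.

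\begin{lemma} \label{dual} Let $N \subset X$ be compact, $p \in N$, and $f \in A$ with $f(p)=0$. For $\zeta \in \T$ set
\[ \Gamma_\zeta = \{x \in N : f(x) = \zeta\} \cup \{x \in \partial N : |f(x)| \leq 1\}. \]
There is a measurable family of probability measures $\mu_\zeta$ on $\Gamma_\zeta$, defined for almost every $\zeta \in \T$, with the following property. For each $a \in A$ there exists $\tilde a \in H^\infty$ with $\tilde a(0) = a(p)$ whose boundary values are
\[ \tilde a^{*}(\zeta) = \int a \, d\mu_\zeta \quad \mbox{a.e. on } \T. \]
\end{lemma}

\begin{proof} The set $\Gamma = \{(\zeta,x) : \zeta \in \T,\ x \in \Gamma_\zeta\}$ is compact. Let $\mathfrak{M}$ be the $A(\D)$-module of finite sums
\[ \Phi(\zeta,x) = \sum_l b_l(\zeta) a_l(x), \qquad b_l \in A(\D),\ a_l \in A. \]
We claim that
\begin{equation} |\Phi(0,p)| \leq \|\Phi\|_\Gamma \quad \mbox{for all } \Phi \in \mathfrak{M}. \label{eq:bpe} \end{equation}
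We may assume that the $b_l$ are polynomials. Then $x \mapsto \Phi(f(x),x)$ belongs to $A$. By (\ref{eq:max}) on $N \cap \{|f| \leq 1\}$, we have $|\Phi(0,p)| \leq |\Phi(f(x),x)|$ for some $x$ in that set with either $|f(x)|=1$ or $x \in \partial N$. In the first case $(f(x),x) \in \Gamma$. In the second case $\T \times \{x\} \subset \Gamma$, and we apply the ordinary maximum principle to $\Phi(\cdot,x)$. This proves (\ref{eq:bpe}).

By the Hahn--Banach and Riesz theorems, the functional $\Phi \mapsto \Phi(0,p)$ is represented by a measure $\mu$ on $\Gamma$ of norm at most one. Since $\mu(\Gamma)=1$, it is a probability measure. For $a \in A$ we have
\begin{equation} \int a(x) \, d\mu = a(p), \qquad \int \zeta^j a(x) \, d\mu = 0 \quad (j \geq 1). \label{eq:moments} \end{equation}
Taking $a=1$ shows that the projection of $\mu$ to $\T$, being real, is $d\theta/2\pi$. Let $\{\mu_\zeta\}$ be the disintegration of $\mu$ over this projection. By (\ref{eq:moments}), the bounded function $\zeta \mapsto \int a \, d\mu_\zeta$ has mean $a(p)$, and its Fourier coefficients of negative index vanish. This is the assertion.
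\end{proof}

Fix $f \in A$. For a nonempty finite set $S$ of positive integers, let
\[ Y_S = \{ y = (x_i)_{i \in S} \in X^S : f(x_i) = f(x_j) \mbox{ for all } i,j \in S \}, \]
and write $f(y)$ for the common value. Let $A_S$ be the algebra on $X^S$ generated by the functions $y \mapsto a(x_i)$, where $a \in A$ and $i \in S$.

\begin{proposition} \label{product} The restriction of $A_S$ to $Y_S$ is a local maximum modulus algebra on $Y_S$.
\end{proposition}

\begin{proof} Take $S = \{1,\ldots,k\}$, write $Y=Y_S$, and extend $f$ to $X^S$ by $f(y)=f(x_1)$. If the proposition is false, Lemma \ref{localize} gives a product $N = N_1 \times \cdots \times N_k$ of compact sets and $P \in A_S$ with $\|P\|_{Y \cap N} > \|P\|_{Y \cap \partial N}$. For small $\delta>0$ this inequality persists with $|P|e^{\delta |f|^2}$ in place of $P$. Let $y^* = (x_i^*)$ maximize the latter function on $Y \cap N$, and set $z^* = f(y^*)$ and $G = P \exp(2\delta \overline{z^*} f)$. Since
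\[ |G| = |P| e^{\delta |f|^2} e^{-\delta |f-z^*|^2} e^{\delta |z^*|^2}, \]
every $y \in Y \cap N$ satisfies
\begin{equation} |G(y)| < |G(y^*)| \quad \mbox{if } f(y) \neq z^* \mbox{ or } y \in \partial N. \label{eq:strict} \end{equation}

For $\rho>0$, apply Lemma \ref{dual} to $N_i$, $x_i^*$ and $(f-z^*)/\rho$, obtaining measures $\mu^i_\zeta$. We claim that
\begin{equation} G(y^*) = \int_{\T} \int_N G \, d(\mu^1_\zeta \times \cdots \times \mu^k_\zeta) \, \frac{|d\zeta|}{2\pi}. \label{eq:rep} \end{equation}
With a product $a_1(x_1) \cdots a_k(x_k)$ in place of $G$, this is the mean value property of the $H^\infty$ function $\tilde a_1 \cdots \tilde a_k$. It extends to $G$ by linearity and uniform approximation on $N$.

By (\ref{eq:rep}) there are $\zeta \in \T$ and $y_\rho = (x_i) \in N$ with $|G(y_\rho)| \geq |G(y^*)|$ such that, for each $i$, either $f(x_i) = z^* + \rho\zeta$, or else $x_i \in \partial N_i$ and $|f(x_i)-z^*| \leq \rho$. By (\ref{eq:strict}) the first alternative cannot hold for all $i$. Hence $y_\rho \in \partial N$. A limit point of $y_\rho$ as $\rho \to 0$ lies in $Y \cap \partial N$ and violates (\ref{eq:strict}).
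\end{proof}

\section{Fibers in planar sets} \label{fibers}

\noindent Throughout this section $X$ is a locally compact subset of $\R^2$, and $A$ is a local maximum modulus algebra on $X$. Boundaries are still taken relative to $X$.

We use one fact from topology: for every continuous map of the complete bipartite graph $K_{3,3}$ into $\R^2$, there are two edges without a common vertex whose images meet (van Kampen \cite{vK}; see also \cite{Tu}). We need it in the following form.

\begin{lemma} \label{graph} For $i,j \in \{1,2,3\}$ let $u_i, v_j \in \R^2$, and let $C_{ij} \subset \R^2$ be a continuum containing $u_i$ and $v_j$. Then $C_{ij} \cap C_{i'j'} \neq \emptyset$ for some $i \neq i'$ and $j \neq j'$.
\end{lemma}

\begin{proof} Otherwise the same disjointness holds for the open $\epsilon$-neighborhoods of the $C_{ij}$, for small $\epsilon$. These neighborhoods are path connected. Joining $u_i$ to $v_j$ in each of them gives a map of $K_{3,3}$ that contradicts the fact just quoted.
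\end{proof}

Set $\eta = 1/200$. In the next proposition the function $g$ is a substitute for properness of $f$.

\begin{proposition} \label{count} Let $N \subset X$ be compact and let $f,g \in A$. Put $N' = \{x \in N : |f(x)| \leq 1\}$, and assume that
\[ \re g \leq 1 \mbox{ on } N', \qquad \re g \leq -1 \mbox{ on } N' \cap \partial N. \]
Choose $d>0$ so that $|f(x)-f(x')| \leq 1/25$ whenever $x,x' \in N$ and $|x-x'| \leq 2d$, and cover $N$ by $q \geq 1$ closed squares of diameter $d$. Then the set
\[ E = \{x \in N : f(x)=0,\ \re g(x) \geq 1-\eta\} \]
has at most $8q^3$ points.
\end{proposition}

\begin{proof} Suppose that $E$ contains $k > 8q^3$ distinct points. Choose $h \in A$ which takes distinct values at these points and satisfies $\|h\|_N \leq 1/2$.

\smallskip
\emph{Step 1: an extremal configuration.} By a \emph{configuration} we mean a point $y = (x_i) \in Y_S$, where $1 \leq |S| \leq k$, with all $x_i \in N'$. For $0<\epsilon \leq \eta$ set
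\[ \Psi(y) = \sum_{i \in S} \left( \re g(x_i) + \epsilon |h(x_i)|^2 \right) + \epsilon \sum_{i,j \in S,\ i<j} \log |h(x_i)-h(x_j)|. \]
The logarithms are nonpositive, so
\begin{equation} \Psi(y) \leq (1+\eta)|S|. \label{eq:size} \end{equation}
Fix $\epsilon$ so small that $\Psi \geq (1-2\eta)k$ at the configuration formed by the $k$ given points.

Let $c = 12\eta$. For each value of $|S|$ the configurations form a compact set, on which $\Psi$ is symmetric and upper semicontinuous. Hence $\Psi - ck|f|^2$ attains its maximum over all configurations at some $y^* = (x_i^*)_{i \in S^*}$. Put $z^* = f(y^*)$ and $w_i = h(x_i^*)$. Then
\begin{equation} \Psi(y^*) - ck|z^*|^2 \geq (1-2\eta)k. \label{eq:large} \end{equation}
It follows that the $w_i$ are distinct and, by (\ref{eq:size}), that $|S^*| \geq 2$ and $|z^*| \leq 1/2$. Write $t = f - z^*$, both on $X$ and on $Y_S$. The maximality of $y^*$ says that every configuration satisfies
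\begin{equation} \Psi(y) - \Psi(y^*) - 2ck \re (\overline{z^*} t) \leq ck|t|^2. \label{eq:contact} \end{equation}

\smallskip
\emph{Step 2: an auxiliary function.} Let $\kappa = \frac12 \min_{i \neq j} |w_i-w_j|$. Choose $s \in (0,1/24)$ so small that
\begin{enumerate}
\item[(a)] $180\,cks^2 < \epsilon \kappa^2$;
\item[(b)] if $\tau$ has modulus $1/2$, and its real and imaginary parts $\alpha, \beta$ satisfy $\alpha \geq 0$ and $\beta^2 \leq 2\alpha^2+3s\alpha$, then $|\arg \tau| < 55^\circ$.
\end{enumerate}
Condition (b) can be met because $\arctan \sqrt2 < 55^\circ$.

Fix a cube root of unity $\omega$. Put $\tau = \overline{\omega}\, t$, and let $\alpha,\beta$ be the real and imaginary parts of $\tau$. For nonempty $S \subset S^*$ let
\[ L_S = \{ y \in Y_S \cap N^S : |t(y)| \leq 1/2 \}. \]
This is a compact set of configurations. On it define
\begin{align*} W(y) = \Psi(y) - \Psi(y^*) &- 2ck \re(\overline{z^*} t) \\ &- \epsilon \sum_{i \in S} |h(x_i)-w_i|^2 + 3ck \re (\tau^2 + 2s\tau). \end{align*}
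Then $W(y^*)=0$. Since $|h|^2 - |h-w_i|^2$ is the real part of a function in $A$, we have
\[ e^{W/\epsilon} = |Qe^P| \quad \mbox{on } L_S, \qquad \mbox{where } P \in A_S, \quad Q = \prod_{i<j} (h(x_i)-h(x_j)). \]
Thus Proposition \ref{product} and Lemma \ref{continuum} give the following.
\begin{enumerate}
\item[($*$)] Each point of $L_S$ at which $W \geq 0$ is joined, by a continuum in $L_S \cap \{W \geq 0\}$, to a point at which either $|t|=1/2$ or some coordinate lies in $\partial N$.
\end{enumerate}

We record two consequences of the inequality $W(y) \geq 0$, for $y \in L_S$. First, (\ref{eq:contact}) gives
\begin{equation} \epsilon \sum_{i \in S} |h(x_i)-w_i|^2 \leq ck \left( |\tau|^2 + 3 \re(\tau^2+2s\tau) \right) = 2ck (2\alpha^2 + 3s\alpha - \beta^2). \label{eq:hyperbola} \end{equation}
Second, (\ref{eq:large}) and the bounds $|z^*|, |t| \leq 1/2$ give
\[ \Psi(y) \geq (1-2\eta)k - \tfrac12 ck - 3ck(\tfrac14 + s) \geq (1-26\eta)k, \]
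and so, by (\ref{eq:size}),
\begin{equation} |S| \geq 3k/4. \label{eq:survive} \end{equation}

\smallskip
\emph{Step 3: moving the configuration.} Apply ($*$) starting at $y^*$. If $|t|=1/2$ at the point reached, stop. Otherwise one of its coordinates $x_i$ lies in $N' \cap \partial N$, and we delete that coordinate. By (\ref{eq:survive}) the new index set is not empty. The terms removed from $W$ have sum at most $-1+\epsilon/4<0$, so $W \geq 0$ at the new configuration, and we may apply ($*$) again. After finitely many steps we stop at a configuration $(e_{i\omega})_{i \in S_\omega}$ with $|t|=1/2$ and $|S_\omega| \geq 3k/4$.

For $i \in S_\omega$ let $C_{i\omega}$ be the union of the $i$-th coordinate projections of the continua used. It is a continuum in $N$ containing $x_i^*$ and $e_{i\omega}$. By (\ref{eq:hyperbola}) we have $\beta^2 \leq 2\alpha^2+3s\alpha$ on $C_{i\omega}$, so $\alpha$ omits the interval $(-3s/2,0)$. Since $\alpha=0$ at $x_i^*$, connectedness gives $\alpha \geq 0$ on $C_{i\omega}$. Where $\alpha \leq 3s$ we have $\beta^2 \leq 27s^2$ and hence $|t| \leq 6s$. Where $\alpha>3s$ we have $\beta^2<3\alpha^2$. Let
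\[ \Sigma_\omega = \{ z \neq 0 : |\arg (\overline{\omega} z)| < 60^\circ \}. \]
We have proved the first of the following two statements about $x \in C_{i\omega}$; the second follows from (\ref{eq:hyperbola}) and (a):
\begin{align} |t(x)| > 6s \ &\Longrightarrow\ t(x) \in \Sigma_\omega, \label{eq:far} \\ |t(x)| \leq 6s \ &\Longrightarrow\ |h(x)-w_i| < \kappa. \label{eq:near} \end{align}
Moreover $1/25 < \frac12 \sin 5^\circ$, so (b) and the choice of $d$ show that
\begin{equation} x \in N,\ |x-e_{i\omega}| \leq 2d \ \Longrightarrow\ t(x) \in \Sigma_\omega \mbox{ and } |t(x)|>6s. \label{eq:end} \end{equation}

\smallskip
\emph{Step 4: the graph.} Carry out Step 3 for all three cube roots of unity. The three sectors $\Sigma_\omega$ are disjoint, as are the open disks of radius $\kappa$ about the $w_i$. Therefore (\ref{eq:far}) and (\ref{eq:near}) imply that
\[ C_{i\omega} \cap C_{i'\omega'} = \emptyset \quad \mbox{whenever } i \neq i' \mbox{ and } \omega \neq \omega'. \]
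Since $|S^*| \leq k$, at least $k/4 > 2q^3$ indices belong to all three sets $S_\omega$. By the pigeonhole principle there are three of these indices, and squares $Q_\omega$ from the given covering, such that $e_{i\omega} \in Q_\omega$ for each of the three indices $i$ and each $\omega$.

If $\omega \neq \omega'$, then $Q_\omega$ is disjoint from $C_{i\omega'}$ by (\ref{eq:end}) and (\ref{eq:far}). It is also disjoint from $Q_{\omega'}$, since otherwise $|e_{i\omega}-e_{i\omega'}| \leq 2d$, and (\ref{eq:end}) would place $t(e_{i\omega'})$ in two different sectors. The nine continua $C_{i\omega} \cup Q_\omega$ join the three points $x_i^*$ to the centers of the three squares, and they contradict Lemma \ref{graph}.
\end{proof}

\begin{corollary} \label{derived} Let $f \in A$, let $F = f^{-1}(0)$, and let $F'$ be the set of non-isolated points of $F$. If $F'$ is not empty, then $A|_{F'}$ is a local maximum modulus algebra on $F'$.
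\end{corollary}

\begin{proof} Suppose not. Since $F'$ is closed, Lemma \ref{localize} gives a compact set $N \subset X$, a point $p \in F' \cap \operatorname{int} N$ and $a \in A$ with
\[ a(p)=1, \qquad |a| \leq 1 \mbox{ on } F' \cap N, \qquad |a|<1 \mbox{ on } F' \cap \partial N. \]
The compact set $\{x \in F \cap \partial N : |a(x)| \geq 1\}$ consists of isolated points of $F$, so it is finite. Remove from $N$ an open neighborhood of each of these points whose closure contains no other point of $F$. We may then assume that $|a|<1$ on $F \cap \partial N$.

Likewise, for each $r>1$ only finitely many points of $F \cap N$ satisfy $|a| \geq r$. Thus the compact set $Z = \overline{\D} \cup a(F \cap N)$ is the union of $\overline{\D}$ and a countable set. Its interior is $\D$ and its complement is connected. Let $R$ be the radial retraction of $\C$ onto $\overline{\D}$, and put
\[ \phi = 1 - \eta/2 + \lambda (R-1), \]
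where $\lambda>0$ is so large that $\re \phi < -2$ on $a(F \cap \partial N)$. By Mergelyan's theorem there is a polynomial $b$ with $\|b-\phi\|_Z < \eta/4$. The function $g = b \circ a \in A$ satisfies
\[ \re g < 1 \mbox{ on } F \cap N, \qquad \re g < -1 \mbox{ on } F \cap \partial N, \qquad \re g(p) > 1-\eta. \]
By compactness, $f/\rho$ and $g$ satisfy the hypotheses of Proposition \ref{count} for small $\rho>0$. The finite set $E$ of that proposition then contains a neighborhood of $p$ in $F$. This is impossible, since $p \in F'$.
\end{proof}

\section{Analytic structure} \label{structure}

\noindent By an \emph{analytic disk at} $p \in X$ we mean a continuous injection $\varphi : \D \to X$ with $\varphi(0)=p$ such that $a \circ \varphi$ is holomorphic for all $a \in A$. If $X \subset \R^2$, then by invariance of domain $\varphi$ is a homeomorphism onto an open subset of $\R^2$.

\begin{lemma} \label{isolated} Let $X$ and $A$ be as in section \ref{fibers}. If $p$ is an isolated zero of some $f \in A$, then there is an analytic disk at $p$.
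\end{lemma}

\begin{proof} Choose a compact neighborhood $N$ of $p$ containing no other zero of $f$, and scale $f$ so that $|f|>2$ on $\partial N$. The set $V = \{x \in N : |f(x)|<1\}$ is open in $X$. For $z \in \D$, Proposition \ref{count} applies to $f-z$ and $g=1$, with $d$ and $q$ independent of $z$. So the fibers of $f : V \to \D$ have a finite maximal cardinality $m$.

We next show that $f$ is open on $V$. Let $x \in V$, and let $L \subset V$ be a compact neighborhood of $x$ containing no other point of its fiber. For $0< \rho < \min_{\partial L} |f-f(x)|$, apply Lemma \ref{dual} to $L$, $x$ and $(f-f(x))/\rho$. Almost every $\Gamma_\zeta$ is nonempty, so the compact set $f(L)$ contains the circle of radius $\rho$ about $f(x)$. Hence $f(L)$ is a neighborhood of $f(x)$.

Let $U$ be the set of points of $\D$ with exactly $m$ preimages in $V$. Given $z_0 \in U$, take disjoint open neighborhoods in $V$ of its preimages. By openness, every $z$ near $z_0$ has a preimage in each of them; by the maximality of $m$, it has exactly one in each and no others. Thus $U$ is open, and $f$ is an $m$-sheeted covering over $U$.

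Let $\sigma$ be a local inverse of this covering, defined near a closed disk $\Delta$, and let $a \in A$. Applying (\ref{eq:max}) to $\sigma(\Delta)$, we get
\[ \|b_1 + b_2 \cdot (a \circ \sigma)\|_\Delta = \|b_1 + b_2 \cdot (a \circ \sigma)\|_{\partial \Delta} \]
for all polynomials $b_1,b_2$, and hence for all $b_1, b_2$ in the disk algebra of $\Delta$. By Theorem \ref{aclr}, $a \circ \sigma$ is holomorphic inside $\Delta$.

Choose $h \in A$ separating the points of one fiber over $U$. For $z \in U$, with preimages $x_1,\ldots,x_m$, set
\[ H(z) = \prod_{i \neq j} (h(x_i)-h(x_j)), \]
and set $H=0$ on $\D \setminus U$. (If $m=1$, the openness argument with $L = N$ shows that $U=\D$, and $H=1$.) Then $H$ is holomorphic on $U$. It is continuous on $\D$: if points of $U$ tend to $z_0 \in \D \setminus U$, then along a subsequence their $m$ preimages converge in $N$ to preimages of $z_0$, two of which must coincide. By Rad\'o's theorem $H$ is holomorphic in $\D$. Since $H \not\equiv 0$, the set $U$ contains a punctured disk $\{0<|z|<r\}$.

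Each component of the covering over this punctured disk is the image of a homeomorphism $\varphi$, defined on $\D \setminus \{0\}$, with $f(\varphi(z)) = rz^l$ for some $l \geq 1$. Since $p$ is the only zero of $f$ in $N$, setting $\varphi(0)=p$ gives a continuous injection of $\D$. Each $a \circ \varphi$ is continuous on $\D$ and holomorphic off the origin, and so is holomorphic on $\D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Fix $p \in X$. We first find an analytic disk at $p$ which is a homeomorphism onto an open subset of $X$. For this we may replace $X$ by an open neighborhood of $p$ and assume that $X \subset \R^2$.

Let $N$ be a compact neighborhood of $p$. Since $A$ separates points, there are $f_1,\ldots,f_n \in A$ which vanish at $p$ and have no common zero on $\partial N$. Put $X_0=X$, and let $X_j$ be the set of non-isolated points of $X_{j-1} \cap f_j^{-1}(0)$. Each $X_j$ is closed in $X$. By Corollary \ref{derived} and induction, $A$ restricts to a local maximum modulus algebra on each nonempty $X_j$.

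The compact set $X_n \cap N$ misses $\partial N$, so it has empty boundary in $X_n$. By (\ref{eq:max}) for the constant function $1$, it is empty. Hence $p \in X_{j-1} \setminus X_j$ for some $j$, which means that $p$ is an isolated zero of $f_j$ on $X_{j-1}$. Lemma \ref{isolated} gives an analytic disk at $p$ in $X_{j-1}$. Its image is open in $\R^2$, and therefore in $X$.

It remains to compare two such disks $\varphi_1,\varphi_2$. Choose $a \in A$ with $a \circ \varphi_2$ nonconstant. The transition homeomorphism $\chi = \varphi_2^{-1} \circ \varphi_1$ satisfies $(a \circ \varphi_2) \circ \chi = a \circ \varphi_1$. It is therefore holomorphic away from the preimages of the critical points of $a \circ \varphi_2$. These form a discrete set, so $\chi$ is holomorphic. Thus the disks form a holomorphic atlas. The same argument shows that this atlas is compatible with any complex structure for which the functions in $A$ are holomorphic, which proves uniqueness.
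\end{proof}

Corollary \ref{uniform} follows at once from Theorem \ref{main}, Rossi's theorem and invariance of domain.

For Corollary \ref{disk} we use two classical facts about a bounded holomorphic function in $\D$ (see \cite{CL}). By Koebe's lemma, it is constant if it tends uniformly to a constant along a sequence of arcs which approach $\T$ and whose diameters are bounded below. By Lindel\"of's theorem, it cannot have different limits along two curves ending at the same point of $\T$.

\begin{proof}[Proof of Corollary \ref{disk}] With the complex structure of Theorem \ref{main}, $\D$ is a simply connected Riemann surface carrying nonconstant bounded holomorphic functions. The uniformization theorem gives a homeomorphism $\psi : \D \to \D$ with $a \circ \psi \in H^\infty$ for all $a \in A$. We show that $\chi = \psi^{-1}$ extends to a homeomorphism of $\overline{\D}$.

Let $\zeta \in \T$ and $U_r = \{z \in \D : |z-\zeta|<r\}$. As $r \to 0$, the connected open sets $\chi(U_r)$ approach $\T$, and $a \circ \psi$ tends to $a(\zeta)$ uniformly on them. Taking $a$ nonconstant, we see from Koebe's lemma that their diameters tend to zero. Hence $\chi$ extends to a continuous map of $\overline{\D}$ onto itself which takes $\T$ into $\T$.

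If $\zeta,\zeta' \in \T$ and $\chi(\zeta)=\chi(\zeta')$, the radii to $\zeta$ and $\zeta'$ are mapped to curves with a common endpoint, along which $a \circ \psi$ tends to $a(\zeta)$ and $a(\zeta')$. By Lindel\"of's theorem $a(\zeta)=a(\zeta')$ for all $a \in A$, and so $\zeta=\zeta'$. Thus $\chi$ is a continuous bijection of $\overline{\D}$, and hence a homeomorphism.
\end{proof}

To allow singular points in Theorem \ref{curves}, we use a theorem of Stolzenberg \cite{St2}: if $K \subset \C^n$ is compact and polynomially convex, and $\gamma$ is a finite union of compact $C^1$ arcs, then the part of the polynomial hull of $K \cup \gamma$ outside $K \cup \gamma$ is empty or is a one-dimensional analytic subvariety of $\C^n \setminus (K \cup \gamma)$.

\begin{proof}[Proof of Theorem \ref{curves}] An analytic curve is locally a finite union of topological disks meeting at a single point, so (1) implies (2).

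Assume (2). Note first that every locally planar open subset of $X$ is an analytic curve. Indeed, Theorem \ref{main} parametrizes it near each point by a holomorphic homeomorphism $\varphi : \D \to X \cap U$, with $U \subset \Omega$ open. As a map into $U$, $\varphi$ is proper, and so its image is a subvariety. Let $Z$ be the closed set of points of $X$ near which $X$ is not a subvariety of pure dimension one, and suppose that $Z \neq \emptyset$.

We claim that the polynomials satisfy (\ref{eq:max}) on $Z$. If not, Lemma \ref{localize} gives a closed ball $B \subset \Omega$, a polynomial $g$ and a point $p \in Z \cap \operatorname{int} B$ with
\[ \|g\|_{Z \cap \partial B} < 1 < |g(p)|. \]
Any sufficiently small radius is allowed in that lemma. So by Sard's theorem we may assume that $\partial B$ misses the singular points of the curve $X \setminus Z$ and meets its regular part transversally. The compact set $X \cap \partial B \cap \{|g| \geq 1\}$ is then contained in a finite union $\gamma$ of smooth arcs in $\partial B$. The set $K = B \cap \{|g| \leq 1\}$ is polynomially convex, and by (\ref{eq:max}) the set $X \cap B$ lies in the polynomial hull of $K \cup \gamma$.

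Since $p \notin K \cup \gamma$, Stolzenberg's theorem shows that near $p$ the set $X$ is contained in an analytic curve. Write this curve locally as a union of branches $V_1,\ldots,V_m$ which are topological disks meeting only at $p$. Each set $X \cap (V_l \setminus \{p\})$ is planar and open in $X$. By Theorem \ref{main} and invariance of domain it is open in $V_l \setminus \{p\}$. It is also closed there, so it is either empty or all of $V_l \setminus \{p\}$. By (\ref{eq:max}), $p$ is not isolated in $X$. Hence near $p$ the set $X$ is a union of branches, contrary to $p \in Z$. This proves the claim.

Now identify an open neighborhood $X'$ in $X$ of some point of $Z$ with a subset of a finite two-dimensional complex. Let $\sigma$ be an open simplex of maximal dimension among those meeting $Z \cap X'$. Then $Z' = Z \cap X' \cap \sigma$ is a nonempty planar open subset of $Z$. By the claim and Theorem \ref{main}, $Z'$ is a surface. Hence $\sigma$ is two-dimensional and $Z'$ is open in $\sigma$, therefore in the complex, and therefore in $X$. But a planar open subset of $X$ is an analytic curve and so cannot meet $Z$. This contradiction shows that $Z$ is empty.
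\end{proof}

\begin{remark} The topological hypotheses in Theorems \ref{main} and \ref{curves} cannot be replaced by a bound on the covering dimension, or by embeddability in $\R^3$. If $E \subset \R$ is a Cantor set, then the polynomials satisfy (\ref{eq:max}) on $\D \times E \subset \C^2$. This set has dimension two and lies in $\R^3$, but is nowhere an analytic curve. Some separation of points is also necessary. If we compose the functions in $A(\D)$ with the map $re^{i\theta} \mapsto \max\{2r-1,0\}e^{i\theta}$, we obtain an algebra satisfying (\ref{eq:max}) on $\D$ whose members are all constant on $\{|z|<1/2\}$.
\end{remark}

\begin{remark} Theorem \ref{main} suggests a question in higher dimensions. Let $A$ be a local maximum modulus algebra on a topological manifold of dimension $2m$, and suppose that (\ref{eq:max}) also holds on the common zero set of any $m-1$ functions in $A$. Must the manifold be an $m$-dimensional complex space on which these functions are holomorphic? We do not know the answer for $m \geq 2$.
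\end{remark}

\end{document}
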